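# Lépingle's inequality and Bourgain's multi-frequency lemma in von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lépingle's $q$-variation inequality for martingales in any semifinite von Neumann algebra. Its distributional form holds in the full classical range, including weak type $(1,1)$. Its norm form, for martingales and for ergodic averages, requires the new and sharp condition $q>p/(p-1)$ in addition to $q>2$. The same method proves the operator-valued version of Bourgain's multi-frequency maximal inequality, a problem raised by Hong, Li, Ricard and Wang. It also shows that every noncommutative $L_2$-martingale has a quadratic variation.

## 1. Introduction

### The problem and earlier work

Lépingle [Le] proved that the $q$-variation of a classical martingale is bounded on $L_p$ for $q>2$ and $1<p<\infty$. Bourgain [B] used this to prove a variational ergodic theorem and his multi-frequency maximal inequality. The classical proofs stop each path whenever it has moved by a given amount. Operator-valued processes have no paths to stop.

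The best previous noncommutative results are of two kinds:

- maximal inequalities, which correspond to $q=\infty$ (Cuculescu [C], Junge [J], Junge–Xu [JX2]);
- square function inequalities along one fixed sequence of times (Pisier–Xu [PX2], Hong–Xu [HX], Hong–Liu–Xu [HLX]).

I know of no earlier result for finite $q$ with the supremum over sequences of times inside the noncommutative norm. In their recent proof of the polynomial ergodic theorem, Hong, Li, Ricard and Wang [HLRW] have to bypass the multi-frequency inequality. They write that a noncommutative analogue of it "appears to be a difficult problem".

### Results

Let $M$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$. Write $L_p=L_p(M)$ and $p'=p/(p-1)$. For a finite sequence $d=(d_k)$ in $M$, put
$$[d]_q=\sup\Big\{\Big(\sum_k\|\alpha d_k\beta\|_q^q\Big)^{1/q}:\ \|\alpha\|_{2q},\|\beta\|_{2q}\le1\Big\}.$$
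For families $w\subset M$ and $u\subset L_p$ indexed by a totally ordered set, put
$$\|w\|_{V_q}=\sup_{i_0<\dots<i_N}\big[(w_{i_0},\,w_{i_1}-w_{i_0},\dots,w_{i_N}-w_{i_{N-1}})\big]_q,$$
$$\|u\|_{L_p(V_q)}=\inf\{\|a\|_{2p}\|w\|_{V_q}\|b\|_{2p}:\ u_i=aw_ib\text{ for all }i\},$$
$$D_u(\lambda)=\inf\{\tau(1-e):\ e\text{ a projection},\ \|(eu_ie)_i\|_{V_q}\le\lambda\}.$$

For matrix algebras, $L_p(V_q)$ is Pisier's vector-valued $L_p$-space [P] for the operator space structure that $V_q$ inherits from $\ell_q$. For commutative $M$, the last two quantities are the $L_p$-norm and the distribution function of the usual $q$-variation. One pair $a,b$, or one projection $e$, must serve all partitions at once.

Let $(E_i)$ be the trace-preserving conditional expectations of a filtration of $M$.

**Theorem A.** Let $2<q<\infty$ and $u=(E_nx)_{n\ge0}$. Then
$$\sup_{\lambda>0}\lambda D_u(\lambda)\le C_q\|x\|_1,\qquad \int_0^\infty\lambda^{p-1}D_u(\lambda)\,d\lambda\le C_{p,q}\|x\|_p^p\quad(1<p<\infty).$$

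**Theorem B.** Let $1<p<\infty$ and $2<q<\infty$. Let $(T_i)$ be either $(E_i)$, with any totally ordered index set, or the averages $A_n=\frac1n\sum_{k=0}^{n-1}\gamma^k$ of a trace-preserving automorphism $\gamma$. If $q>p'$, then
$$\|(T_ix)_i\|_{L_p(V_q)}\le C_{p,q}\|x\|_p.$$
If $q\le p'$, then in neither case is there a constant valid for all matrix algebras.

**Theorem C.** Let $L\ge2$, and let $\xi_1,\dots,\xi_L\in\mathbb R$ satisfy $|\xi_k-\xi_l|\ge1$ for $k\ne l$. Let $\Pi_j$ be the Fourier projection onto $\bigcup_k[\xi_k-2^{-j},\xi_k+2^{-j}]$, and let $\mathcal N=L_\infty(\mathbb R)\bar\otimes M$. Then, with an absolute constant $C$,
$$\|(\Pi_jf)_{j\ge0}\|_{L_2(\mathcal N;\ell_\infty)}\le C(\log L)^{3/2}\|f\|_2 .$$

Up to a constant, the left side is the least $\|a\|_2$ such that the real and imaginary parts of every $\Pi_jf$ lie between $-a$ and $a$. Bourgain's scalar bound [B, Lemma 4.1] is $C(\log L)^2$. I do not claim that the exponent $3/2$ is optimal.

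**Theorem D.** Let $\tau(1)=1$, let $(M_t)_{0\le t\le1}$ be a right-continuous filtration, and let $x_t=E_tx$ with $x\in L_p$, $2\le p<\infty$. Then $[x]_\sigma=\sum_k|x_{t_k}-x_{t_{k-1}}|^2$ converges in $L_{p/2}$ as the mesh of the partition $\sigma=\{t_k\}$ of $[0,1]$ tends to $0$.

Norm convergence was known under continuity assumptions, by Łuczak [Łu] and Jekel–Kemp–Nikitopoulos [JKN]. For general martingales, Junge and Perrin [JP] define the bracket as a weak limit along an ultrafilter and defer the question of whether it depends on the ultrafilter. By Theorem D it does not.

### Method

Our method has a parallel in Łuczak's paper [Łu]. He reads path properties as operator norm properties after cutting by a large projection. He then splits increments into a part that is small in operator norm and a part controlled by the trace, and finishes with Hölder's inequality and the square function estimate of [PX2].

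In [Łu] the splitting comes from a hypothesis, Segal continuity. We show that every martingale has a splitting of this kind at every scale (Lemma 1 and Proposition 3). This replaces stopping times. Expressing jump inequalities through such splittings goes back, in the classical case, to Pisier and Xu [PX1]; see also [MSZ].

## 2. Tools

Implicit constants depend only on the exponents. We write $\pm u\le a$ for $-a\le u\le a$. For a sequence $u$ we put $du_n=u_n-u_{n-1}$, with $u_{-1}=0$.

We use three published theorems.

**(T1)** [PX2] For $2\le p<\infty$ and $x_n=E_nx$, we have $\|\sum|dx_n|^2\|_{p/2}\lesssim\|x\|_p^2$.

**(T2)** [J, JX2] Let $T_n=E_n$ or $A_n$. If $1<p<\infty$ and $b\in L_p^+$, there is $a$ with $T_nb\le a$ for all $n$ and $\|a\|_p\lesssim\|b\|_p$. Dually, $\|\sum T_nv_n\|_r\lesssim\|\sum v_n\|_r$ for $v_n\ge0$ and $1\le r<\infty$. The same holds for the adjoints $T_n^*$.

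**(T3)** [PR] Given $x\in L_1$ and $\lambda>0$, the martingale $(E_nx)$ is a sum of martingales $u^1+u^2+u^3$ with the following properties:

- $\sup_n\|u^1_n\|_2^2\lesssim\lambda\|x\|_1$;
- $\sum_n\|du^2_n\|_1\lesssim\|x\|_1$;
- $eu_n^3e=0$ for all $n$, for some projection $e$ with $\tau(1-e)\lesssim\|x\|_1/\lambda$.

We also use the operator monotonicity of $a\mapsto a^s$ for $0\le s\le1$, and four elementary facts.

**(F1)** If $\pm u\le a$ and $\pm h\le v$, then $\tau(uh)\le\tau(av)$.

**(F2)** If $\pm u\le a$, then $u=a^{1/2}\tilde ua^{1/2}$ for a unique self-adjoint contraction $\tilde u$ supported on the support of $a$. The correspondence $u\mapsto\tilde u$ is linear and preserves order.

**(F3)** If $0\le g\le b$ and $\|g\|_\infty\le c$, then $g\le2\min(b,c)$. Indeed, $g\le2(ege+e^\perp ge^\perp)$ with $e=1_{[0,c]}(b)$.

**(F4)** If $\pm h\le m$, then $\pm(\alpha^*h\beta+\beta^*h\alpha)\le\alpha^*m\alpha+\beta^*m\beta$. This follows by polarization.

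Let $1<p<\infty$ and $r=p'$. For finite self-adjoint sequences, set
$$\|u\|_{L_p(\ell_\infty)}=\inf\{\|a\|_p:\pm u_n\le a\},\qquad \|h\|_{L_r(\ell_1)}=\inf\Big\{\Big\|\sum v_n\Big\|_r:\pm h_n\le v_n\Big\}.$$
The infima are attained, by weak compactness.

These reflexive norms are dual under the pairing $\sum\tau(u_nh_n)$, as in [J]. One inequality is (F1). For the other, suppose $\|u\|_{L_p(\ell_\infty)}>c$. Separate $(u_n,-u_n)_n$ from the closed convex set of sequences having a positive majorant of norm at most $c$. The separating functional $(h_n^+,h_n^-)_n$ is positive and satisfies $\sum\tau(u_n(h_n^+-h_n^-))>c\|\sum(h_n^++h_n^-)\|_r$.

For $t\ge1$, define
$$K_p(t,u)=\inf\big\{\|z\|_{L_p(\ell_\infty)}+t^{-1}\|dy\|_{L_p(\ell_1)}:\ u=y+z\big\}.$$
Put $H_n=\sum_{k\ge n}h_k$, so that $\sum\tau(y_nh_n)=\sum\tau(dy_nH_n)$. By duality, $K_p(t,u)$ is the supremum of $\sum\tau(u_nh_n)$ over those $h$ for which there are $v_n$ and $b$ with
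$$\pm h_n\le v_n,\qquad\Big\|\sum v_n\Big\|_r\le1,\qquad\pm H_n\le b,\qquad\|b\|_r\le1/t.\tag{1}$$

## 3. Splitting a martingale

The first splitting is an operator version of Skorokhod's reflection in an interval. The scalar version is used in the theory of truncated variation [Ło].

**Lemma 1.** Let $(x_n)_{0\le n\le N}$ be a self-adjoint $L_2$-martingale and let $\lambda>0$. Put $\pi(s)=\max(-\lambda,\min(s,\lambda))$ and define
$$z_{-1}=0,\qquad z_n=\pi(z_{n-1}+dx_n),\qquad y_n=x_n-z_n,\qquad W=\sum_n|dy_n|.$$
Then $y$ and $z$ are adapted, and
$$\|z_n\|_\infty\le\lambda,\qquad\|W\|_1\le\frac{\|x_N\|_2^2}{2\lambda},\qquad\|W\|_2\lesssim\|x_N\|_2+\frac{\|x_N\|_4^2}{\lambda}.$$

*Proof.* With $\zeta=z_{n-1}+dx_n$ we have $dy_n=\zeta-\pi(\zeta)$. The scalar inequality $2\lambda|s-\pi(s)|\le s^2-\pi(s)^2$ gives
$$2\lambda|dy_n|\le(z_{n-1}+dx_n)^2-z_n^2.$$
Summing over $n$,
$$2\lambda W\le\sum_n(z_{n-1}dx_n+dx_nz_{n-1})+\sum_ndx_n^2 .$$
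The first sum consists of martingale differences. It has trace $0$ and $L_2$-norm at most $2\lambda\|x_N\|_2$. The second sum has trace $\|x_N\|_2^2$, and (T1) bounds its $L_2$-norm. ∎

For the $L_p$ splitting we need a trace inequality. For $1<r\le2$ and $X,Z\in L_r^+$, put
$$Q(Z,X)=\tau\big((Z^{r-1}-X^{r-1})(Z-X)\big).$$

**Lemma 2.** If $0\le X,Z\le c\in L_r$ and $y=y^*\in L_{r'}$, then $Q(Z,X)\ge0$ and
$$|\tau(y(Z-X))|^2\le\frac2{r-1}\,Q(Z,X)\,\tau(c^{2-r}y^2).$$

*Proof.* For $r=2$ this is Cauchy–Schwarz, so let $r<2$. Suppose first that $Z=\sum s_ie_i$ and $X=\sum t_jf_j$ have finite spectra and that $y\in L_2\cap L_{r'}$. Omitting the pair with $s_i=t_j=0$, we have
$$Q(Z,X)=\sum_{i,j}(s_i^{r-1}-t_j^{r-1})(s_i-t_j)\|e_if_j\|_2^2,$$
$$|\tau(y(Z-X))|\le\sum_{i,j}|s_i-t_j|\,\|e_if_j\|_2\,\|f_jye_i\|_2 .$$
Concavity of $s^{r-1}$ gives
$$(r-1)(s-t)^2\le(s^{r-1}-t^{r-1})(s-t)(s^{2-r}+t^{2-r}).$$
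By Cauchy–Schwarz,
$$(r-1)|\tau(y(Z-X))|^2\le Q(Z,X)\,\tau\big((Z^{2-r}+X^{2-r})y^2\big).$$
Spectral approximation and Hölder's inequality extend this to all $X,Z,y$. Finally, $Z^{2-r},X^{2-r}\le c^{2-r}$. ∎

**Proposition 3 (jump inequality).** Let $2\le p<\infty$ and $t\ge1$. For self-adjoint $x,u_0,\dots,u_N\in L_p$:

(a) $K_p(t,(E_nx)_{n\le N})\lesssim t^{-1/2}\|x\|_p$;

(b) $K_p(t,u)\lesssim t^{-1/2}\|\sum u_n^2\|_{p/2}^{1/2}$.

*Proof.* Take $h,v_n,b$ as in (1). Here $r=p'\le2$.

(a) Put $x_n=E_nx$ and
$$Y_n=E_n(b+H_n),\qquad X_n=E_n(b+H_{n+1}),\qquad H_{N+1}=0.$$
By (T2) there is $c$ with $0\le X_n,Y_n\le c$ and $\|c\|_r\lesssim1/t$. For $n\ge1$ let
$$\delta_n=Y_n-X_{n-1}=(E_n-E_{n-1})(b+H_n),\qquad Z_n=X_{n-1}+\delta_n/2.$$
Then
$$\sum_{n\ge0}\tau(x_nh_n)=\tau(x_0H_0)-\tau((x_N-x_0)b)+\sum_{n\ge1}\tau(dx_n\delta_n).\tag{2}$$
The first two terms on the right are $O(\|x\|_p/t)$.

Let $\Phi(X)=\tau(X^r)$. Hölder's and Young's inequalities give the tangent inequality
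$$\Phi(Y)-\Phi(X)\ge r\tau(X^{r-1}(Y-X))\qquad(X,Y\ge0).$$
Apply it from $X_{n-1}$ to $Z_n$ and from $Z_n$ to $Y_n$. Since $E_{n-1}\delta_n=0$, we have $\tau(X_{n-1}^{r-1}\delta_n)=0$. Hence
$$\Phi(Y_n)-\Phi(X_{n-1})\ge rQ(Z_n,X_{n-1}).$$
Next, $Y_n-X_n=E_nh_n$, so the tangent inequality at $Y_n$ and (F1) give
$$\Phi(Y_n)-\Phi(X_n)\le r\tau(Y_n^{r-1}h_n)\le r\tau(c^{r-1}v_n).$$
Telescoping these two estimates, we obtain
$$\sum_{n\ge1}Q(Z_n,X_{n-1})\le\|c\|_r^{r-1}+\Phi(X_N)\lesssim t^{1-r}.$$

Now apply Lemma 2, Cauchy–Schwarz, Hölder's inequality with $\frac{2-r}r+\frac2p=1$, and (T1):
$$\Big|\sum_{n\ge1}\tau(dx_n\delta_n)\Big|^2\lesssim t^{1-r}\,\tau\Big(c^{2-r}\sum dx_n^2\Big)\lesssim t^{1-r}t^{r-2}\|x\|_p^2=t^{-1}\|x\|_p^2 .$$
Together with (2), this proves (a).

(b) We have $\pm h_n\le2b$. Apply Lemma 2 with $X=2b$, $Z=2b+h_n$, $c=4b$ and $y=u_n$. By (F1), $Q(Z,X)\le\tau(c^{r-1}v_n)$, and these numbers sum to $O(t^{1-r})$. Conclude by Cauchy–Schwarz and Hölder as in (a). ∎

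## 4. The jump inequality for ergodic averages

We follow the classical comparison with the dyadic martingale [JKRW].

**Proposition 4.** For $2\le p<\infty$, $t\ge1$ and $x=x^*\in L_p$,
$$K_p(t,(A_nx)_{1\le n\le N})\lesssim t^{-1/2}\|x\|_p.$$

*Proof.* **Transference.** It suffices to treat the shift on $\ell_\infty(\mathbb Z)\bar\otimes M$, for which $A_nf(s)=\frac1n\sum_{i=0}^{n-1}f(s+i)$. Indeed, put $f(s)=\gamma^s(x)1_{[0,2N)}(s)$. Then $A_nf(s)=\gamma^s(A_nx)$ for $0\le s<N$ and $n\le N$. Evaluating a splitting at each such $s$ and applying $\gamma^{-s}$ gives
$$N^{1/p}K_p(t,(A_nx))\le K_p(t,(A_nf)),$$
while $\|f\|_p=(2N)^{1/p}\|x\|_p$.

**Decomposition.** Let $P_k$ be the average over dyadic blocks of length $2^k$. For $2^k\le n<2^{k+1}$ and $0\le j\le k$, let $n(j)$ be $n$ rounded down to a multiple of $2^{k-j}$. Then
$$A_n=P_k+\sum_{j\ge0}U_n^j,\qquad U^0_n=A_{2^k}-P_k,\qquad U_n^j=A_{n(j)}-A_{n(j-1)}\quad(1\le j\le k),$$
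where $U_n^j=0$ for $j>k$.

Repeating terms consecutively does not increase $K_p$, and reversing a sequence at most doubles it. So Proposition 3(a) handles the term $P_kf$.

Let $\Lambda_{j,k}$ be the set of nonzero values of $U^j_n$ for $2^k\le n<2^{k+1}$. It has at most $2^j$ elements, each taken on an interval of values of $n$. By Proposition 3(b), it remains to find $\delta>0$ such that
$$\Big\|\sum_k\sum_{U\in\Lambda_{j,k}}|Uf|^2\Big\|_{p/2}^{1/2}\lesssim2^{-\delta j}\|f\|_p.\tag{3}$$
Write $f=\sum_{i\ge1}g_i$ with $g_i=(P_{i-1}-P_i)f$, and put $g_i=0$ for $i\le0$. For $m\in\mathbb Z$, let $R_{j,m}f$ be the column with entries $Ug_{k+m}$, where $k\ge0$ and $U\in\Lambda_{j,k}$.

**An $L_p$ bound.** For $j\ge1$, the kernel of each $U\in\Lambda_{j,k}$ has $\ell_1$-norm at most $2^{1-j}$. The absolute values of these kernels sum to at most $2^{1-k}1_{[0,2^{k+1})}$. Operator convexity of $|\cdot|^2$ therefore gives
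$$\sum_{U\in\Lambda_{j,k}}|Ug|^2\lesssim2^{-j}(A_{2^{k+1}}+P_k)|g|^2 .$$
It gives the same bound for $j=0$. By the dual form of (T2), followed by (T1), $\|R_{j,m}f\|_p\lesssim2^{-j/2}\|f\|_p$ for all $2\le p<\infty$.

**An $L_2$ bound.** Let $g=g_{k+m}$ and $2^k\le n<2^{k+1}$.

- If $m\le0$, then $g$ has mean zero on dyadic blocks of length $2^{k+m}$. Hence $P_kg=0$, and only the two incomplete end blocks contribute to $A_ng$. Thus $\|A_ng\|_2\le2^{m+1}\|g\|_2$.
- If $m\ge1$, then $g$ is constant on dyadic blocks of length $\ell=2^{k+m-1}$. Hence $P_kg=g$ and $\|g(\cdot+i)-g\|_2^2\le4(i/\ell)\|g\|_2^2$. Thus $\|A_ng-g\|_2\lesssim2^{-m/2}\|g\|_2$.

It follows that $\|R_{j,m}f\|_2\lesssim2^{(j-|m|)/2}\|f\|_2$. A geometric mean with the previous bound gives $\|R_{j,m}f\|_2\lesssim2^{-j/4-|m|/8}\|f\|_2$. Interpolating with the $L_{2p}$ bound and summing over $m$ proves (3). ∎

## 5. Proofs of Theorems A and B

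### The jump inequality for $p<2$

Let $1<p<2$, $0<\theta<1/p'$ and $x=x^*$. We claim that, on any finite index set,
$$K_p(t,(T_nx))\lesssim t^{-\theta}\|x\|_p.\tag{4}$$
Take $h$ as in (1), with $r=p'>2$. Put $a=\sum v_n+tb$, so that $\|a\|_r\le2$. Write $h_n=a^{1/2}\tilde h_na^{1/2}$ by (F2), and define
$$S(\alpha,\beta)=\sum_nT_n^*(\alpha\tilde h_n\beta).$$
The sequence $(\alpha\tilde h_n\alpha^*)$ has $L_s(\ell_1)$-norm at most $\|\alpha\|_{2s}^2$. Its tails have $L_s(\ell_\infty)$-norm at most $\|\alpha\|_{2s}^2/t$.

After polarization, the case $p=2$ of Propositions 3 and 4 gives
$$\|S(\alpha,\beta)\|_2\lesssim t^{-1/2}\|\alpha\|_4\|\beta\|_4,$$
and (T2) gives
$$\|S(\alpha,\beta)\|_s\lesssim\|\alpha\|_{2s}\|\beta\|_{2s}\qquad(r<s<\infty).$$
Bilinear complex interpolation yields $\|S(a^{1/2},a^{1/2})\|_r\lesssim t^{-\eta/2}$, where $\frac1r=\frac\eta2+\frac{1-\eta}s$. As $s\to\infty$, $\eta/2\to1/r$. Since $\sum\tau(T_n(x)h_n)=\tau(xS(a^{1/2},a^{1/2}))$, this proves (4).

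### From jumps to variation

**Lemma 5.** If $\|d_k\|_\infty\le A$, $\pm d_k\le v_k$ and $\|\sum v_k\|_\infty\le B$, then $[d]_q\le A^{1-1/q}B^{1/q}$.

*Proof.* The bilinear map $(\alpha,\beta)\mapsto(\alpha d_k\beta)_k$ has norm at most $A$ from $M\times M$ to $\ell_\infty(M)$. By (F2),
$$\sum\|\alpha d_k\beta\|_1\le\sum\|\alpha v_k^{1/2}\|_2\|v_k^{1/2}\beta\|_2\le B\|\alpha\|_2\|\beta\|_2 .$$
Interpolate between these two bounds. ∎

*Proof of the inequality in Theorem B.* Let $x=x^*$ and $u_i=T_ix$. Since $q>\max(2,p')$, we can choose
$$1/q<\sigma<\theta<\min(1/2,1/p').$$
By Propositions 3 and 4 and by (4), if $\|x\|_p$ is a sufficiently small constant, then $K_p(t,u|_F)\le t^{-\theta}$ for all finite $F$ and all $t\ge1$.

Fix $j\ge0$. Consider the set of $a_j\in L_p^+$ with $\|a_j\|_p\le2$ for which there is a splitting $u|_F=y^j+z^j$ satisfying
$$\pm z_n^j\le2^{-j\theta}a_j,\qquad\pm dy_n^j\le v_n^j,\qquad\sum_nv_n^j\le2^{j(1-\theta)}a_j .$$
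This set is nonempty and weakly compact, and it decreases as $F$ grows. So one $a_j$ works for every $F$.

Put $a=\sum_j2^{-j(\theta-\sigma)}a_j$. Then $\|a\|_p\lesssim1$ and $\pm u_i\le2a$. Write $u_i=a^{1/2}w_ia^{1/2}$ by (F2). On each $F$ we have $w=\tilde y^j+\tilde z^j$, where $\|\tilde z_n^j\|_\infty\le2^{-j\sigma}$ and $\sum_n\tilde v_n^j\le2^{j(1-\sigma)}$. Therefore
$$w=\tilde y^0+\sum_{j\ge1}(\tilde y^j-\tilde y^{j-1}),\qquad\tilde y^j-\tilde y^{j-1}=\tilde z^{j-1}-\tilde z^j .$$
Lemma 5 applies to the increments of the $j$-th term with $A\lesssim2^{-j\sigma}$ and $B\lesssim2^{j(1-\sigma)}$. Hence
$$\|w\|_{V_q}\lesssim\sum_{j\ge0}2^{j(1/q-\sigma)}<\infty.$$
For general $x$, use the sum of the operators $a$ constructed for its real and imaginary parts. ∎

### Sharpness

Let $2<q\le p'$. We use the matrix filtration familiar from [JX1].

Let $N=2^J$, and let $M$ be the matrix algebra on the orthonormal basis $\epsilon_0,\dots,\epsilon_N$, with the usual trace and matrix units $e_{kl}$. Let $M_n$ be spanned by the diagonal matrices and the $e_{kl}$ with $k,l\le n$. Take $x=N^{-1/2}\sum_{k=1}^Ne_{k0}$. Then $\|x\|_p=1$ and $E_nx=N^{-1/2}\sum_{k=1}^ne_{k0}$.

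Suppose $E_nx=aw_nb$ with $\|w\|_{V_q}\le1$. Fix $m=2^j$ with $0\le j<J$, and divide $\{1,\dots,N\}$ into $m$ equal intervals. Let $\eta_k$ be the normalized Haar vector of the $k$-th interval. Let $d_k$ be the increment of $w$ over the left half of that interval. Then
$$|\langle ad_kb\epsilon_0,\eta_k\rangle|=\tfrac12m^{-1/2}.\tag{5}$$

Let $\alpha$ be the projection onto the span of the vectors $a^*\eta_k$, and let $\beta$ be the projection onto $\mathbb Cb\epsilon_0$. Since $\alpha$ has rank at most $m$, we get $\sum_k\|\alpha d_k\beta\|_q^q\le m^{1/2}$. So $\|\alpha d_k\beta\|_q\le2m^{-1/(2q)}$ for at least $m/2$ indices $k$. For those indices, (5) gives
$$\|a^*\eta_k\|\,\|b\|_{2p}\ge\tfrac14m^{-1/2+1/(2q)}\ge\tfrac14m^{-1/(2p)} .$$

The Haar vectors $\eta$ of all $J$ levels are orthonormal, so $\sum_\eta\|a^*\eta\|^{2p}\le\|a\|_{2p}^{2p}$. Therefore
$$\|a\|_{2p}\|b\|_{2p}\ge\tfrac14(J/2)^{1/(2p)},$$
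which is unbounded as $J\to\infty$.

For ergodic averages, let $R$ be a large integer. Let $\gamma$ be conjugation by $\operatorname{diag}(1,e^{i\theta_1},\dots,e^{i\theta_N})$ with $\theta_k=R^{-2k}$. As $R\to\infty$,
$$A_{R^{2n+1}}x\to x-E_nx\qquad(0\le n\le N).$$
For large $R$, the finitely many coefficients corresponding to (5) are thus at least $\frac14m^{-1/2}$, and the same argument applies. This completes the proof of Theorem B. ∎

### Proof of Theorem A

We have $\|(cw_ic')\|_{V_q}\le\|c\|_\infty\|w\|_{V_q}\|c'\|_\infty$. Taking the infimum of two projections therefore gives
$$D_{u+u'}(\lambda+\lambda')\le D_u(\lambda)+D_{u'}(\lambda').$$

Let $2\le s<\infty$. By Theorem B, $E_nx=aw_nb$ with $\|w\|_{V_q}\le1$ and $\|a\|_{2s}^2,\|b\|_{2s}^2\lesssim\|x\|_s$. The projection $1_{[0,\lambda]}(aa^*)\wedge1_{[0,\lambda]}(b^*b)$ shows that
$$D_u(\lambda)\lesssim\lambda^{-s}\|x\|_s^s.\tag{6}$$

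For $x\in L_1$, use (T3). Inequality (6) with $s=2$ handles $u^1$, and the projection in (T3) removes $u^3$. For $u^2$, put
$$v=\sum_n\big(|\operatorname{Re}du_n^2|+|\operatorname{Im}du_n^2|\big),\qquad e=1_{[0,\lambda]}(v).$$
Then $\tau(1-e)\lesssim\|x\|_1/\lambda$, and Lemma 5 gives $\|(eu_n^2e)\|_{V_q}\le2\lambda$. This proves the weak type $(1,1)$ bound.

Finally, fix $s>\max(p,2)$. Splitting $x$ spectrally at height $\lambda$ gives
$$D_u(2\lambda)\lesssim\lambda^{-1}\tau(|x|1_{|x|>\lambda})+\lambda^{-s}\tau(|x|^s1_{|x|\le\lambda}).$$
Multiply by $\lambda^{p-1}$ and integrate. ∎

## 6. Proof of Theorem C

In this section $\tau$ denotes the trace of $\mathcal N$, and all constants are absolute. We say that $a$ *majorizes* $(g_j)$ if $\pm\operatorname{Re}g_j\le a$ and $\pm\operatorname{Im}g_j\le a$ for all $j$.

Put $\chi_k(s)=e^{2\pi i\xi_ks}$. For a unit interval $I$ and vectors $c_k$ in a Hilbert space, the mean value inequality of [MV] gives
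$$\int_I\Big\|\sum_k\chi_k(s)c_k\Big\|^2ds\lesssim\sum_k\|c_k\|^2.\tag{7}$$

### Step 1: reduction to a martingale model

Fix a real even Schwartz function $\varphi$ with $1_{[-1/4,1/4]}\le\hat\varphi\le1_{[-1/2,1/2]}$. Put $f_k=\varphi*(\bar\chi_kf)$, so that $\sum\|f_k\|_2^2\le\|f\|_2^2$.

Let $S_j$ be the Fourier projection onto $[-2^{-j},2^{-j}]$, and let $P_j$ be the average over dyadic intervals of length $2^j$. For $j\ge2$ we have $\Pi_jf=\sum_k\chi_kS_jf_k$. Define
$$G_jf=\sum_k\chi_kP_jf_k .$$

We use the standard Hilbert space estimate
$$\sum_j\|(S_j-P_j)h\|_2^2\lesssim\|h\|_2^2.\tag{8}$$
To verify it, it suffices to show $\|(S_j-P_j)h\|_2\lesssim2^{-|i-j|/2}\|h\|_2$ when $\hat h$ is supported in $2^{-i-1}<|\xi|\le2^{-i}$. For $i\ge j$ this follows from Poincaré's inequality. For $i<j$ we have $S_jh=0$ and $h=F'$ with $\|F\|_2\lesssim2^i\|h\|_2$. Then
$$\|P_jh\|_2^2\lesssim2^{-j}\sum_n\|F(n2^j)\|^2\lesssim2^{-j}\big(2^{-j}\|F\|_2^2+\|F\|_2\|h\|_2\big)\lesssim2^{i-j}\|h\|_2^2.$$

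On an interval $I=[n,n+1)$, a smooth function $h$ satisfies $h(s)=\int_Ih+\int_I\kappa(s,t)h'(t)\,dt$ for a fixed kernel with $|\kappa|\le1$. Apply this to $h=(S_j-P_j)f_k$, whose derivative on $I$ is $(S_jf_k)'$. Minkowski's inequality, (7) and (8) give
$$\sum_{j\ge2}\|\Pi_jf-G_jf\|_2^2\lesssim\sum_{j\ge2}\sum_k\Big(\|(S_j-P_j)f_k\|_2^2+4^{-j}\|f_k\|_2^2\Big)\lesssim\|f\|_2^2 .$$

Any square-summable sequence $(g_j)$ in $L_2$ is majorized by $(\sum g_j^*g_j+g_jg_j^*)^{1/2}$. This handles the errors above, as well as $\Pi_0f$ and $\Pi_1f$. By weak compactness, it remains to majorize $(G_jf)_{0\le j\le J}$ with a bound independent of $J$.

Put
$$\varepsilon=\frac1{8\log_2L},\qquad\frac1{p_\pm}=\frac12\mp\varepsilon .$$
In Steps 2 and 3, $f$ is a projection with $\tau(f)=1$, and $g_j=G_jf$.

### Step 2: a majorant in $L_{p_+}$

The columns $X_j=(P_jf_k)_{k\le L}$, for $j=J,\dots,0$, form a martingale. They satisfy $\|X_j\|_2\le1$ and $\|X_j\|_\infty\le\lambda_0:=\sqrt L\|\varphi\|_1$.

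Apply Lemma 1 to $\begin{pmatrix}0&X_j^*\\X_j&0\end{pmatrix}$ at the levels $\lambda_i=2^{-i}\lambda_0$. Since $\pi$ is odd, the construction preserves this off-diagonal form. We obtain splittings $X=Y^i+Z^i$ into columns that are constant on the intervals $[n,n+1)$, with $Y^0=0$.

Put $U^i=Y^{i+1}-Y^i=Z^i-Z^{i+1}$. Then $X=\sum_{i\ge0}U^i$ in operator norm, and
$$\|U_j^i\|_\infty\le2\lambda_i,\qquad\sum_j\|dU_j^i\|_1\le2/\lambda_i .$$
Differences are taken in the martingale order. The product rule now shows that $B_i=\sum_j|d(U^iU^{i*})_j|$ satisfies
$$U_j^iU_j^{i*}\le B_i,\qquad\|B_i\|_1\le8 .$$

Let $\chi$ be the row $(\chi_1,\dots,\chi_L)$, and put $g_j^i=\chi U_j^i$. Then $g_j=\sum_ig_j^i$ and $g_j^ig_j^{i*}\le\chi B_i\chi^*$. The matrix $B_i$ is positive and constant on each $I=[n,n+1)$. By (7), the Gram matrices $\int_I\chi^*\chi$ are uniformly bounded. Hence $\tau(\chi B_i\chi^*)\lesssim1$.

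Also $\|g_j^i\|_\infty\lesssim L2^{-i}$. By (F3) there are $b_i$ with $g_j^ig_j^{i*}\le b_i$ for all $j$, $\|b_i\|_1\lesssim1$ and $\|b_i\|_\infty\lesssim L^24^{-i}$. It follows that
$$\|b_i\|_{p_+/2}\lesssim(L^24^{-i})^{2\varepsilon}\lesssim2^{-4\varepsilon i}.$$
By the operator Cauchy–Schwarz inequality,
$$g_jg_j^*\le b:=\Big(\sum_i2^{-2\varepsilon i}\Big)\sum_i2^{2\varepsilon i}b_i,\qquad\|b\|_{p_+/2}\lesssim\varepsilon^{-2}.$$

Replacing each $\xi_k$ by $-\xi_k$ replaces $g_j$ by $g_j^*$. So we also have $g_j^*g_j\le b'$ with the same bound on $b'$. Since
$$(\operatorname{Re}g)^2+(\operatorname{Im}g)^2=\tfrac12(gg^*+g^*g),$$
the operator $a=(b+b')^{1/2}$ majorizes $(g_j)$, and $\|a\|_{p_+}\lesssim1/\varepsilon$.

### Step 3: one majorant in both $L_{p_-}$ and $L_{p_+}$

Comparing kernels gives $\pm h\le LP_j(|\varphi|*f)$ for $h=\operatorname{Re}g_j$ and for $h=\operatorname{Im}g_j$. By (T2) and (F3), all these $h$ satisfy $\pm h\le Lm$ for a single $m$ with $\|m\|_{4/3},\|m\|_\infty\lesssim1$.

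Let $e=1_{(L^{-12},\infty)}(m)$. Since $p_\pm\ge8/5$,
$$\tau(e)\lesssim L^{16},\qquad\|me^\perp\|_{p_\pm}\lesssim L^{-12(1-4/(3p_\pm))}\le L^{-2}.$$
Apply (F4) with $\alpha=L^{-1/2}e$ and $\beta=L^{1/2}e^\perp$ to the off-diagonal corners of $h$. Together with $\pm e^\perp he^\perp\le Lme^\perp$, this gives
$$\pm(h-ehe)\le m+2L^2me^\perp .$$
Also $\pm ehe\le eae$, and
$$\|eae\|_{p_-}\le\tau(e)^{2\varepsilon}\|a\|_{p_+}\lesssim1/\varepsilon.$$
So $eae+m+2L^2me^\perp$ majorizes $(g_j)$ and has norm $O(1/\varepsilon)$ in both $L_{p_-}$ and $L_{p_+}$.

By rescaling the trace, a projection $f$ of any finite trace $\rho$ yields a majorant whose $L_{p_\pm}$-norms are $O(\varepsilon^{-1}\rho^{1/p_\pm})$.

### Step 4: general $f$

We may assume $f\ge0$. As in [CR], use the binary expansion $f=\sum_{k\in\mathbb Z}2^kr_k$, where the $r_k$ are spectral projections of $f$. The numbers $\mu_k=4^k\tau(r_k)$ satisfy $\sum\mu_k\le\|f\|_2^2$.

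Let $a_k$ be the majorant from Step 3 for $2^kr_k$. For $k\ge l$,
$$\tau(a_ka_l)\le\|a_k\|_{p_-}\|a_l\|_{p_+}\lesssim\varepsilon^{-2}2^{-2\varepsilon(k-l)}\mu_k^{1/2+\varepsilon}\mu_l^{1/2-\varepsilon}\le\varepsilon^{-2}2^{-2\varepsilon(k-l)}(\mu_k+\mu_l).$$
Hence $\|\sum a_k\|_2^2\lesssim\varepsilon^{-3}\|f\|_2^2$. The operator $\sum a_k$ majorizes $(G_jf)$, which proves the theorem. ∎

## 7. Proof of Theorem D

**Splitting in continuous time.** Let $f$ be a bounded self-adjoint martingale and let $\lambda>0$. Apply Lemma 1 along finite subsets of $[0,1]$, keeping the partial sums of $|dy|$. Take weak $L_2$-limits along an ultrafilter refining inclusion.

This gives an adapted splitting $f=y+z$ and an increasing family $W_t\in L_2^+$ such that
$$\|z_t\|_\infty\le\lambda,\qquad\pm(y_t-y_s)\le W_t-W_s\quad(s\le t).$$
By monotonicity, $W$ has right limits in $L_2$, and hence so do $y$ and $z$. Both $f$ and the filtration are right-continuous. Passing to right limits for $t<1$, we may therefore assume that $W$ is right-continuous.

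Let $x$ be a second bounded self-adjoint martingale. Split it in the same way at level $\mu$, as $x=y'+z'$ with increasing family $W'$.

**Riemann sums.** We claim that $I_\sigma=\sum_k(x_{t_k}-x_{t_{k-1}})f_{t_{k-1}}$ converges in $L_1$ as the mesh $|\sigma|$ tends to $0$.

Let $\sigma'=\{s_i\}$ refine $\sigma$, and write $\Delta_i$ for the increment over $(s_{i-1},s_i]$. Let $S$ be the set of pairs $i<l$ whose intervals lie in the same interval of $\sigma$. With $B(x,f)=\sum_{(i,l)\in S}\Delta_lx\,\Delta_if$, we have
$$I_{\sigma'}-I_\sigma=B(x,f)=B(x,z)+B(z',y)+B(y',y).$$
Summing first over $i$ and using orthogonality gives $\|B(x,z)\|_2\le2\lambda\|x_1\|_2$. Summing first over $l$ gives $\|B(z',y)\|_1\le2\mu\tau(W_1)$.

For the third term, put $v_i=\Delta_iW$ and $v_l'=\Delta_lW'$. For a contraction $c\in M$, (F2) gives
$$|\tau(c\,\Delta_ly'\Delta_iy)|\le\|v_i^{1/2}c\,v_l'^{1/2}\|_2\,\|v_l'^{1/2}v_i^{1/2}\|_2 .$$
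By Cauchy–Schwarz,
$$\|B(y',y)\|_1^2\le\|W_1\|_2\|W_1'\|_2\sum_{(i,l)\in S}\tau(v_iv_l').$$

The function $(s,t)\mapsto\tau(W_sW_t')$ is right-continuous and has nonnegative rectangular increments. It therefore defines a finite positive measure $\nu$ on $(0,1]^2$. The last sum is at most $\nu\{(s,t):0<t-s\le|\sigma|\}$, which tends to $0$ with $|\sigma|$.

Choose $\lambda$ small, then $\mu$, then $|\sigma|$. Comparing two partitions with their common refinement proves the claim.

**Conclusion.** By bilinearity, the claim holds for all bounded martingales. For $x\in M$ we have, as in [Łu],
$$[x]_\sigma=|x_1|^2-|x_0|^2-2\operatorname{Re}\sum_k(x_{t_k}-x_{t_{k-1}})^*x_{t_{k-1}} .$$
So $[x]_\sigma$ converges in $L_1$. By (T1) it is bounded in every $L_s$ with $s<\infty$, so it converges in $L_{p/2}$.

Finally, (T1) and Hölder's inequality give
$$\|[x]_\sigma-[x']_\sigma\|_{p/2}\lesssim\|x-x'\|_p(\|x\|_p+\|x'\|_p)$$
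uniformly in $\sigma$. Since $M$ is dense in $L_p$, the theorem follows. ∎
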